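\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\car}{\mathscr{S}}
\newcommand{\good}{\mathscr{G}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Renormalization for compressible viscous fluids]{Renormalization of the continuity equation in the energy class of compressible viscous fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

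\begin{abstract}
We consider non-negative solutions of $\de_t\rho+\dv(\rho u)=0$, where $u$ is a Sobolev field whose divergence is not restricted. For $u\in L^2_tH^1_x$ the DiPerna--Lions lemma shows that square integrable solutions are renormalized. We lower the exponent $2$ to the optimal value $2-2/d$ for $d\ge3$, and to $L\log L$ for $d=2$, and we treat all Sobolev exponents $p>1$. In particular, every finite energy weak solution of the three-dimensional compressible Navier--Stokes equations with adiabatic exponent $\gamma\ge4/3$ is renormalized. The proof decomposes the Lebesgue measure into weighted characteristics whose weights may vanish, following an idea of Bredies, Carioni and Fanzon. We give two applications. The first is a uniqueness criterion, together with an example showing that for uniqueness the DiPerna--Lions exponent cannot be lowered. The second is the existence of weak solutions to a viscous two-fluid model, for all data of finite energy, when one of the two adiabatic exponents lies between $3/2$ and $9/5$.
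\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove that non-negative solutions of the continuity equation are renormalized in a range of exponents which contains the whole Lions--Feireisl theory of compressible viscous fluids. Let $d\ge2$, $1<p<\infty$ and $Q=I\times U$, where $I$ is an open interval and $U\subset\R^d$ is open. We consider distributional solutions $\rho\ge0$ of
\begin{equation}\label{CE}
\de_t\rho+\dv(\rho u)=f\quad\text{in }Q,
\end{equation}
where $\rho,\rho u,f\in L^1_\loc(Q)$ and
\begin{equation}\label{sob}
u\in L^p_\loc\big(I;W^{1,p}_\loc(U;\R^d)\big).
\end{equation}
Nothing is assumed on $\dv u$ beyond \eqref{sob}. A solution is \emph{renormalized} if
\begin{equation}\label{ren}
\de_t\beta(\rho)+\dv(\beta(\rho)u)+\big(\rho\beta'(\rho)-\beta(\rho)\big)\dv u=f\beta'(\rho)
\end{equation}
for every $\beta\in C^1[0,\infty)$ such that $\beta$ and $(1+z)\beta'(z)$ are bounded. By the commutator lemma of DiPerna and Lions \cite{DL}, this holds when $\rho\in L^{p'}_\loc(Q)$, where $p'=p/(p-1)$. We determine how far this exponent can be lowered (Theorem~\ref{main}). We then apply the result to uniqueness (Theorem~\ref{uniq}) and to the existence theory for mixtures (Theorem~\ref{twofluid}).

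The question comes from the isentropic Navier--Stokes system
\begin{equation}\label{NS}
\de_t\rho+\dv(\rho u)=0,\qquad
\de_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma=\mu\Delta u+(\mu+\lambda)\nabla\dv u .
\end{equation}
Its energy inequality gives
\begin{equation}\label{energy}
\rho\in L^\infty_tL^\gamma_x,\qquad \rho|u|^2\in L^\infty_tL^1_x,\qquad u\in L^2_tH^1_x,
\end{equation}
with $L\log L$ in place of $L^\gamma$ if $\gamma=1$. In three dimensions Lions \cite{Lions} constructed weak solutions for $\gamma\ge9/5$, which is the range where an additional estimate on the pressure places $\rho$ in $L^2$. Feireisl \cite{Fe} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} reached $\gamma>3/2$ by showing that \eqref{ren} passes from approximate solutions to their limit. That argument uses the momentum equation and the form of the pressure, and it does not apply to an arbitrary weak solution. Accordingly, \eqref{ren} is a separate requirement in the definition of weak solution \cite{FNP,NoSt}. To our knowledge it has remained open whether this requirement is redundant for $\gamma<9/5$, a range which includes the monatomic gas, $\gamma=5/3$. The threshold $9/5$ appears again in the theory of non-monotone pressure laws \cite{BJ} and of mixtures \cite{VWY,NP,Wen}.

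More is known when the divergence is bounded, so that a regular Lagrangian flow exists \cite{DL,Amb}. Some integrability of $\rho$ is needed even then, as Modena and Sz\'ekelyhidi showed \cite{MS}. Caravenna and Crippa \cite{CC} treated integrable solutions for $p>d$. The work closest to ours is that of Bru\`e, Colombo and De Lellis \cite{BCD}. They proved that non-negative solutions in $L^\infty_tL^\kappa_x$ are transported by the regular Lagrangian flow, and hence are unique, if $\frac1p+\frac{d-1}{d\kappa}<1$. Bru\`e, Colombo and Kumar \cite{BCK} gave counterexamples under the opposite strict inequality. Sign-changing solutions and the optimal range of uniqueness are studied in the recent preprints \cite{CS,Hu}, and we claim no novelty for fields with bounded divergence. Such a bound is not available for \eqref{NS}. Without it a regular Lagrangian flow need not exist, and we shall see that uniqueness fails below $L^{p'}$.

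We replace the flow by a construction of Bredies, Carioni and Fanzon \cite{BCF}. They proved that a positive solution of $\de_t\varrho+\dv(v\varrho)=g\varrho$ with $v,g\in L^2(\varrho)$ is a superposition of curves $t\mapsto h(t)\delta_{X(t)}$, where the weight $h$ may vanish and become positive again. Compactness is obtained by normalizing each weight to have integral one, which is allowed by homogeneity. We apply this idea to the Lebesgue measure, which solves the inhomogeneous equation with $v=u$ and $g=\dv u$. The weight then plays the role of the Jacobian. The underlying cone is that of \cite{LMS}, and a description of compressible flows by curves in this cone also appears in \cite{GNV}.

The paper is organized as follows. Section~\ref{sec:prel} collects preliminary results. In Section~\ref{sec:cone} we decompose the Lebesgue measure and prove a uniqueness property of the resulting characteristics. Section~\ref{sec:main} contains the proof of the main theorem, and Sections~\ref{sec:uniq} and~\ref{sec:two} contain the two applications. We first state the results.

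\subsection{Main result}
Set
\[
q:=\frac{d-1}{d}\,p',\qquad
\Phi(z):=\begin{cases} z^q&\text{if }p<d,\\ z\log(e+z)&\text{if }p=d,\\ z&\text{if }p>d.\end{cases}
\]

\begin{theorem}\label{main}
Assume \eqref{sob}. Let $\rho_1,\dots,\rho_N\ge0$ solve \eqref{CE} with sources $f_1,\dots,f_N$, and suppose that $\Phi(\rho_i)\in L^1_\loc(Q)$ for all $i$. Then each $\rho_i$ is renormalized. More generally, with $\rho=(\rho_i)_i$ and $f=(f_i)_i$,
\begin{equation}\label{renN}
\de_t\beta(\rho)+\dv(\beta(\rho)u)+\big(\rho\cdot\nabla\beta(\rho)-\beta(\rho)\big)\dv u=f\cdot\nabla\beta(\rho)
\end{equation}
for every $\beta\in C^1([0,\infty)^N)$ such that $\beta$ and $(1+|z|)\nabla\beta(z)$ are bounded.
\end{theorem}

For $p<d$ the exponent $q$ is optimal, see Remark~\ref{rem:sharp}. The case $p=2$ answers the question raised above.

\begin{corollary}\label{corNS}
Let $\gamma\ge2-2/d$. Every non-negative distributional solution of the first equation in \eqref{NS} which satisfies \eqref{energy} locally is renormalized.
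\end{corollary}

This covers $\gamma\ge1$ in the plane and $\gamma\ge4/3$ in space. The momentum equation is not used.

The mechanism of the proof is the following. On a time interval where $h>0$, a trajectory carrying the mass of $\rho$ cannot meet $X$ without coinciding with it. Hence, if $f=0$, the quantity $h(t)\rho(t,X(t))$ is constant there. At the zeros of $h$, different characteristics can exchange mass. This can destroy uniqueness, but it leaves no trace in \eqref{ren}, because $h\,\beta(\rho)$ tends to zero together with $h$.

\subsection{Uniqueness for the Cauchy problem}
Let $u\in L^p(0,T;W^{1,p}(\R^d;\R^d))$ and $\rho_0\ge0$ have bounded support, with $\Phi(\rho_0)\in L^1$. By a \emph{solution of the Cauchy problem} we mean a function $\rho\ge0$ with bounded support such that $\Phi(\rho),\rho u\in L^1((0,T)\times\R^d)$ and
\[
\int_0^T\!\!\int\rho\,(\de_t\f+u\cdot\nabla\f)\,dx\,dt+\int\rho_0\,\f(0,\cdot)\,dx=0\quad\text{for all }\f\in C_c^\infty([0,T)\times\R^d).
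\]

\begin{theorem}\label{uniq}
\begin{enumerate}
\item[(i)] If a solution $\rho$ of the Cauchy problem satisfies $\rho\,(\dv u)^-\in L^1$, then it is the only solution.
\item[(ii)] For every $1\le\kappa<p'$ there are $T>0$, an autonomous field $u\in W^{1,p}(\R^d;\R^d)$ with compact support, and $\rho_0\in C_c^\infty(\R^d)$, for which the Cauchy problem has infinitely many renormalized solutions in $C([0,T];L^\kappa)$. If $p\ge2$, the field is continuous.
\end{enumerate}
\end{theorem}

Thus, when the divergence is not restricted, renormalization and uniqueness have different thresholds. For $d=3$ and $p=2$ they are $4/3$ and $2$.

\subsection{Weak solutions for a two-fluid model}
In a smooth bounded domain $U\subset\R^3$ consider the system
\begin{equation}\label{TF}
\begin{gathered}
\de_t\rho+\dv(\rho u)=0,\qquad \de_tn+\dv(nu)=0,\qquad u|_{\de U}=0,\\
\de_t(Ru)+\dv(Ru\otimes u)+\nabla P=\mu\Delta u+(\mu+\lambda)\nabla\dv u,
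\end{gathered}
\end{equation}
where $R=\rho+n$, $P=\rho^\gamma+n^\alpha$, $\mu>0$ and $2\mu+3\lambda\ge0$. Vasseur, Wen and Yu \cite{VWY} and Novotn\'y and Pokorn\'y \cite{NP} constructed weak solutions when $\gamma>9/5$ and $n_0$ is dominated by a multiple of $\rho_0$. Domination excludes regions occupied by the second fluid alone. It was removed in \cite{VWY} under further restrictions on the exponents, and by Wen \cite{Wen} whenever both exponents are at least $9/5$. Theorem~\ref{main} allows one exponent to go down to the threshold $3/2$ of the single-fluid theory.

\begin{theorem}\label{twofluid}
Let $\frac32<\alpha<\frac95$ and $\gamma\ge\frac{6\alpha}{5\alpha-3}$. Then, for every $T>0$ and all initial data of finite energy, \eqref{TF} has a finite energy weak solution in $(0,T)\times U$.
\end{theorem}

Every $\gamma\ge2$ is admissible, and for $\alpha=5/3$ the condition is $\gamma\ge15/8$. We do not treat the case where both exponents are below $9/5$. Remark~\ref{rem:mix} shows that the continuity equations alone cannot give the compactness needed there.

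\section{Preliminaries}\label{sec:prel}

Functions are identified with fixed finite Borel representatives, and $C$ denotes a constant which may change from line to line. We write $\Om$ for the closed unit ball of $\R^d$. After localizing and rescaling we shall work under the assumption
\begin{equation}\label{stand}
u\in L^p(0,1;W^{1,p}(\R^d;\R^d)),\qquad u(t,x)=0\ \text{ for }|x|\ge1/2 .
\end{equation}

\subsection{Trajectories of a non-negative solution}
We use the following form of Smirnov's decomposition theorem \cite[Theorem C]{Sm}; see also \cite[Section 3]{BB}. There are no cycles, because the time component of $\rho(1,u)$ is non-negative.

\begin{theorem}\label{smirnov}
Let $\rho\ge0$ have compact support in $\R^{1+d}$ and solve \eqref{CE} there, with $\rho,\rho u,f\in L^1$. Then there is a finite positive measure $\eta$ on absolutely continuous curves $\xi\colon[a,b]\to\R^d$, where $a<b$ depend on $\xi$, which is concentrated on solutions of $\dot\xi=u(t,\xi)$ and satisfies, for every Borel $\phi\ge0$,
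\begin{gather*}
\iint\phi\rho\,dx\,dt=\int\!\!\int_a^b\phi(t,\xi(t))\,dt\,d\eta,\\
\iint\phi f^+dx\,dt=\int\phi(a,\xi(a))\,d\eta,\qquad
\iint\phi f^-dx\,dt=\int\phi(b,\xi(b))\,d\eta .
\end{gather*}
\end{theorem}

\subsection{Maximal functions}
Let $M$ be the Hardy--Littlewood maximal operator in the variable $x$. For $G\ge0$ put $M_\e G(x):=\sup_{r\ge\e}\fint_{B_r(x)}G$. Define
\[
W(z):=\begin{cases}(1+z)^{\frac{d-p}{d-1}}&\text{if }p<d,\\ \log(e+z)&\text{if }p=d,\\ 1&\text{if }p>d.\end{cases}
\]
Then, for all $y,z\ge0$,
\begin{equation}\label{young}
y\,W(z)\le C\big(\Phi(y)+(1+z)^p\big).
\end{equation}
For $p<d$ this is Young's inequality, since $W(z)^{q'}=(1+z)^p$. For $p=d$ it follows by considering $z\le y$ and $z>y$ separately.

The next two lemmas are proved in the Appendix. The first is a variant of the asymmetric Lusin--Lipschitz inequality of \cite{BCD}. The second is the device used in \cite{Ja,BC} to handle maximal functions of integrable functions. Here it gives the endpoint exponent.

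\begin{lemma}\label{asym}
Let $v\in W^{1,p}(\R^d;\R^d)$ and $g=M|\nabla v|$. If $x,y$ are Lebesgue points of $v$ at which $g$ is finite, then for every $\e>0$
\[
|v(x)-v(y)|\le C(\e+|x-y|)\Big(M_\e|\nabla v|^p(x)+W(g(x))+W(g(y))\Big),
\]
where $C$ depends only on $d$ and $p$.
\end{lemma}

\begin{lemma}\label{olog}
If $0\le G\in L^1((0,1)\times\R^d)$, then $\int_0^1\!\int_\Om M_\e G\,dx\,dt=o(\log(1/\e))$ as $\e\to0$.
\end{lemma}

\section{Decomposition of the Lebesgue measure}\label{sec:cone}

Throughout this section we assume \eqref{stand}.

\subsection{Curves in the cone}
Let
\[
\car:=\Big\{\zeta=(h,z)\in C([0,1];\R\times\R^d)\ :\ |z|\le h,\ \int_0^1h\,dt=1\Big\}.
\]
With the uniform distance this is a complete separable metric space. On $\{h>0\}$ we set $X:=z/h\in\Om$, and we also write $\zeta=(X,h)$. Products such as $h\,\phi(t,X)$ are understood to be zero where $h=0$. If $\phi$ is continuous on $[0,1]\times\Om$, the map $\zeta\mapsto h\,\phi(\cdot,X)$ is continuous from $\car$ to $C[0,1]$.

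For $p\ge2$ the following statement is a special case of the superposition principle of \cite{BCF}. Since we need every $p>1$, we give a proof, which follows their strategy.

\begin{proposition}\label{decomp}
There is a finite positive Borel measure $\sigma$ on $\car$ such that
\begin{equation}\label{rep}
\int_\Om\phi\,dx=\int_\car h(t)\,\phi(X(t))\,d\sigma\quad\text{for all }t\in[0,1]\text{ and all Borel }\phi\ge0 .
\end{equation}
Moreover, for $\sigma$-a.e.\ $(X,h)$ the weight $h$ is absolutely continuous, $X$ is locally absolutely continuous in $\{h>0\}$, and
\begin{equation}\label{ODE}
\dot X=u(t,X),\qquad \dot h=h\,\dv u(t,X)\qquad\text{a.e.\ in }\{h>0\}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $\sigma$.}
Let $u_k$ be smooth fields, supported in the interior of $\Om$, which converge to $u$ in $L^p(0,1;W^{1,p})$. Let $X_k$ be the flow of $u_k$, let $J_k$ be its Jacobian, and put $\bar J_k(x):=\int_0^1J_k(t,x)\,dt$. Define $\sigma_k$ as the image of the measure $\bar J_k\,dx$ on $\Om$ under the map
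\[
x\mapsto \big(J_k(\cdot,x),\,J_k(\cdot,x)X_k(\cdot,x)\big)/\bar J_k(x)\in\car .
\]
By the change of variables formula $\sigma_k$ satisfies \eqref{rep}. Taking $\phi=1$ and integrating in time gives $\sigma_k(\car)=|\Om|$.

Put $V_k:=(\dv u_k,\,u_k+x\dv u_k)$, and define $V$ from $u$ in the same way. Then $V_k\to V$ in $L^p((0,1)\times\Om)$, and $\sigma_k$-a.e.\ curve solves $\dot\zeta=hV_k(t,X)$. Let $E_k(\zeta):=\int_0^1h|V_k(t,X)|^p\,dt$. By \eqref{rep} we have $\int E_k\,d\sigma_k\le C$. Since $\int_0^1h\,dt=1$, H\"older's inequality gives, $\sigma_k$-a.e.,
\[
\|h\|_\infty\le1+E_k^{1/p},\qquad \int_0^1|\dot\zeta|^p\,dt\le\|h\|_\infty^{p-1}E_k .
\]
By the Arzel\`a--Ascoli theorem and Chebyshev's inequality the sequence $(\sigma_k)$ is tight. Let $\sigma$ be the narrow limit of a subsequence. As $\int\|h\|_\infty^p\,d\sigma_k\le C$, identity \eqref{rep} passes to the limit for continuous $\phi$. It then holds for Borel $\phi\ge0$.

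\emph{Step 2: the characteristic system.}
For a Borel map $Z\colon[0,1]\times\Om\to\R^{1+d}$ of class $L^1$ set
\[
\Delta_Z(\zeta):=\sup_{t\in[0,1]}\Big|\zeta(t)-\zeta(0)-\int_0^th\,Z(s,X)\,ds\Big|,
\]
which is defined $\sigma$-a.e.\ by \eqref{rep}. Suppose that $Z$ is continuous. Then $\Delta_Z$ is continuous on $\car$ and $\int\Delta_Z\,d\sigma_k\le\|Z-V_k\|_{L^1}$. Hence $\int\Delta_Z\,d\sigma\le\|Z-V\|_{L^1}$. By \eqref{rep} we also have $\int|\Delta_Z-\Delta_V|\,d\sigma\le\|Z-V\|_{L^1}$. Letting $Z\to V$ in $L^1$, we find $\Delta_V=0$ $\sigma$-a.e. Thus $\zeta$ is absolutely continuous and $\dot\zeta=hV(t,X)$, which gives \eqref{ODE} by the quotient rule.
\end{proof}

\subsection{Uniqueness of the characteristics}
Define $w:=W(M|\nabla u|)$ outside a negligible Borel set, on which we put $w:=+\infty$. We choose this set so that Lemma~\ref{asym} applies to $u(t,\cdot)$ at any two points where $w(t,\cdot)$ is finite. Since $p>1$, we have $M|\nabla u|\in L^p$. By \eqref{young},
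\begin{equation}\label{rhow}
\int_0^1\!\!\int_\Om\rho\,w\,dx\,dt<\infty\quad\text{whenever }\rho\ge0\text{ and }\Phi(\rho)\in L^1((0,1)\times\Om).
\end{equation}
This applies in particular to $\rho=1$. We call a curve $\xi$, defined on a compact interval $J$, \emph{admissible} if it is absolutely continuous, $\dot\xi=u(t,\xi)$ a.e., and $\int_Jw(t,\xi(t))\,dt<\infty$.

By Lemma~\ref{olog} there is a sequence $\e_k\to0$ such that
\[
\sum_k\frac1{\log(1/\e_k)}\int_0^1\!\!\int_\Om M_{\e_k}|\nabla u|^p\,dx\,dt<\infty .
\]
In view of \eqref{rep}, there is therefore a Borel set $\good\subset\car$ of full $\sigma$-measure whose elements solve \eqref{ODE} and satisfy
\begin{equation}\label{goodset}
\int_0^1h\,w(t,X)\,dt<\infty,\qquad \int_0^1h\,M_{\e_k}|\nabla u|^p(t,X)\,dt=o(\log(1/\e_k)).
\end{equation}

\begin{lemma}\label{nobranch}
Let $(X,h)\in\good$, let $J\subset\{h>0\}$ be a compact interval, and let $t_0\in J$.
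\begin{enumerate}
\item[(i)] If $\xi$ is admissible on $J$ and $\xi(t_0)=X(t_0)$, then $\xi=X$ on $J$.
\item[(ii)] If $(X',h')\in\good$, $h'(t_0)>0$ and $X'(t_0)=X(t_0)$, then on $J$ we have $X'=X$ and $h'=ch$ for a constant $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the logarithmic functional of \cite{CDL}. By Lemma~\ref{asym}, for $t\in J$,
\[
\log\Big(1+\frac{|\xi(t)-X(t)|}{\e_k}\Big)\le C\int_J\Big(M_{\e_k}|\nabla u|^p(s,X)+w(s,X)+w(s,\xi)\Big)\,ds .
\]
The weight $h$ has a positive minimum on $J$, so the right-hand side is $o(\log(1/\e_k))$ by \eqref{goodset}. This forces $\xi(t)=X(t)$.

(ii) Let $J'$ be the component of $J\cap\{h'>0\}$ containing $t_0$. By \eqref{goodset}, $X'$ is admissible on compact subintervals of $J'$, so $X'=X$ on $J'$ by (i). By \eqref{ODE} the quotient $h'/h$ is constant on $J'$. Hence $h'$ is bounded away from zero on $J'$. Thus $J'$ is both open and closed in $J$, and $J'=J$.
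\end{proof}

\section{The renormalization theorem}\label{sec:main}

\subsection{Balance of mass along characteristics}
The next result is the Lagrangian form of \eqref{CE}. Notice that $\sigma$ depends only on $u$.

\begin{theorem}\label{lagr}
Assume \eqref{stand}, and let $\sigma$ be as in Proposition~\ref{decomp}. Let $\rho\ge0$ solve \eqref{CE} in $(0,1)\times\R^d$ and vanish for $x\notin\Om$, with $\Phi(\rho),\rho u,f\in L^1$. Then, for $\sigma$-a.e.\ $(X,h)$, the function
\[
m(t):=h(t)\,\rho(t,X(t))
\]
agrees a.e.\ in $\{h>0\}\cap(0,1)$ with a locally absolutely continuous function, and $\dot m=h\,f(t,X)$.
\end{theorem}

\begin{proof}
The conclusion is local in $(0,1)$. Multiplying $\rho$ by cut-off functions of time, we may therefore assume that it has compact support in $(0,1)\times\R^d$. Removing a $\sigma$-negligible set from $\good$, we may also assume that $\int_0^1h|f(t,X)|\,dt<\infty$ on $\good$.

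Let $\eta$ be given by Theorem~\ref{smirnov}. By \eqref{rhow}, $\eta$-a.e.\ curve is admissible. For all $t$ outside a negligible set $\mathcal N$,
\begin{equation}\label{slice}
\int_B\rho(t,x)\,dx=\eta\big(\{a\le t\le b,\ \xi(t)\in B\}\big)\quad\text{for all Borel }B\subset\R^d .
\end{equation}
Fix $s<t$ in $(0,1)\setminus\mathcal N$. Let $\good_{s,t}$ be the set of $(X,h)\in\good$ with $h>0$ on $[s,t]$, and on this set define
\[
D(X,h):=m(t)-m(s)-\int_s^th\,f(\tau,X)\,d\tau .
\]
We claim that $D=0$ $\sigma$-a.e.\ in $\good_{s,t}$. By inner regularity it is enough to show that $\sigma(K)=0$ for every compact set $K\subset\good_{s,t}$ on which $D$ has a fixed strict sign. Put
\[
K_\tau:=\{X(\tau):(X,h)\in K\},\qquad \mathcal T:=\{(\tau,x):\tau\in[s,t],\ x\in K_\tau\}.
\]
These sets are compact.

\emph{Step 1: no mass crosses the tube $\mathcal T$.}
By Lemma~\ref{nobranch}(i), for every admissible $\xi$ the function $\tau\mapsto\mathbf 1_{\mathcal T}(\tau,\xi(\tau))$ is constant on $[a,b]\cap[s,t]$. Since $f\in L^1$, we have $a,b\notin\{s,t\}$ for $\eta$-a.e.\ curve. For such curves
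\[
\mathbf 1_{\{a\le t\le b,\ \xi(t)\in K_t\}}-\mathbf 1_{\{a\le s\le b,\ \xi(s)\in K_s\}}
=\mathbf 1_{\mathcal T}(a,\xi(a))-\mathbf 1_{\mathcal T}(b,\xi(b)).
\]
Integrating with respect to $\eta$ and using \eqref{slice}, we get
\begin{equation}\label{tube}
\int_{K_t}\rho(t,x)\,dx-\int_{K_s}\rho(s,x)\,dx=\iint_{\mathcal T}f\,dx\,d\tau .
\end{equation}

\emph{Step 2: lifting to the cone.}
By Lemma~\ref{nobranch}(ii), the Borel set
\[
K^*:=\{(X,h)\in\good:\ h(\tau)>0,\ X(\tau)\in K_\tau\}
\]
does not depend on $\tau\in[s,t]$. Moreover, each of its elements agrees on $[s,t]$ with an element of $K$, up to a positive factor in $h$. Hence $K\subset K^*\subset\good_{s,t}$, and $D$ has the same strict sign on all of $K^*$. By \eqref{rep}, identity \eqref{tube} says that $\int_{K^*}D\,d\sigma=0$. So $\sigma(K^*)=0$, and the claim follows.

\emph{Step 3: conclusion.}
By Fubini's theorem, for $\sigma$-a.e.\ $(X,h)$ the identity $D=0$ holds for a.e.\ pair $s<t$ such that $[s,t]\subset\{h>0\}$. Thus $m(t)-\int_0^thf(\tau,X)\,d\tau$ is a.e.\ constant on each component of $\{h>0\}$.
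\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\f\in C_c^\infty(Q)$. Choose $\chi_1,\chi_2\in C_c^\infty(Q;[0,1])$ with $\chi_1=1$ near the support of $\f$ and $\chi_2=1$ near the support of $\chi_1$. Replace $u$, $\rho_i$ and $f_i$ by
\[
\chi_2u,\qquad\chi_1\rho_i,\qquad\chi_1f_i+\rho_i(\de_t\chi_1+u\cdot\nabla\chi_1).
\]
This preserves \eqref{CE} and changes nothing near the support of $\f$. After rescaling time and space, \eqref{stand} holds, $\f$ is supported in $(0,1)\times\Om$, and Theorem~\ref{lagr} applies to each $\rho_i$. We have to show that the integrable function
\[
\Psi:=\beta(\rho)(\de_t\f+u\cdot\nabla\f)+\Big[\big(\beta(\rho)-\rho\cdot\nabla\beta(\rho)\big)\dv u+f\cdot\nabla\beta(\rho)\Big]\f
\]
has integral zero.

Consider a curve $(X,h)\in\good$ for which $h\Psi(t,X)\in L^1(0,1)$ and the conclusion of Theorem~\ref{lagr} holds for every $i$. This is the case $\sigma$-a.e. Let $m=(m_i)_i$ be the continuous representative, and let $J$ be a component of $\{h>0\}\cap(0,1)$. The function
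\[
\Theta(t):=h(t)\,\beta\big(m(t)/h(t)\big)\,\f(t,X(t))
\]
is locally absolutely continuous in $J$. By \eqref{ODE} and Theorem~\ref{lagr} we have $\dot\Theta=h\Psi(t,X)$ a.e. Moreover $\Theta$ tends to zero at both ends of $J$. Indeed $\beta$ is bounded, and at each end either $h$ tends to zero or $\f$ vanishes. Therefore $\int_Jh\Psi(t,X)\,dt=0$. Summing over the components and using \eqref{rep}, we obtain
\[
\int_0^1\!\!\int_\Om\Psi\,dx\,dt=\int_\car\int_0^1h\,\Psi(t,X)\,dt\,d\sigma=0 .
\]
This proves Theorem~\ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{corNS}]
Take $p=2$. The flux is locally integrable, since $\rho|u|\le\rho+\rho|u|^2$. If $d\ge3$, then $q=2-2/d\le\gamma$. If $d=2$, then $\rho\log(e+\rho)$ is locally integrable for every $\gamma\ge1$. In both cases Theorem~\ref{main} applies.
\end{proof}

\begin{remark}[Initial and boundary values]\label{rem:init}
Let $\rho_1,\dots,\rho_N$ be solutions of the Cauchy problem, and denote the vector of initial data by $\rho_0$. For $t<0$ set $u:=0$ and $\rho:=\rho_0$. The extensions solve \eqref{CE} with $f=0$ in $(-1,T)\times\R^d$. Hence \eqref{renN} holds with initial datum $\beta(\rho_0)$. This includes no-slip flows in a bounded domain, for which the continuity equation is required to hold after extension by zero. If $\beta(0)=0$, testing with $T-t$ gives
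\begin{equation}\label{integrated}
\int_0^T\!\!\int\beta(\rho)\,dx\,dt=T\int\beta(\rho_0)\,dx-\int_0^T\!\!\int(T-t)\big(\rho\cdot\nabla\beta(\rho)-\beta(\rho)\big)\dv u\,dx\,dt .
\end{equation}
\end{remark}

\begin{remark}[Optimality]\label{rem:sharp}
Let $p<d$ and $1\le\kappa<q$. In \cite{BCK} a divergence-free field in $L^\infty_tW^{1,p}_x$ is constructed which admits two different non-negative solutions in $L^\infty_tL^\kappa_x$ with the same initial datum. Suppose that Theorem~\ref{main} held with $\kappa$ in place of $q$. Arguing as in Remark~\ref{rem:init} with $\beta=\arctan$, we would obtain two different bounded solutions with the same datum, contrary to \cite{DL}. This optimality concerns \eqref{CE} alone, and not solutions of the full system \eqref{NS}.
\end{remark}

\section{Uniqueness and non-uniqueness for the PDE}\label{sec:uniq}

\subsection{Proof of Theorem \ref{uniq}(i)}
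We extend the solutions backwards in time as in Remark~\ref{rem:init} and rescale. We may then assume that \eqref{stand} holds, that all solutions vanish outside $\Om$, and that $u=0$ and $\rho=\rho_0$ for $t<1/2$. In particular $\sigma$-a.e.\ curve is constant on $[0,1/2]$.

Put $m_0:=h(0)\rho_0(X(0))$. If $m_0>0$, let $J_0$ be the component of $\{h>0\}$ containing $0$. By Theorem~\ref{lagr}, for every solution $\tilde\rho$ and $\sigma$-a.e.\ curve with $m_0>0$, we have $h\tilde\rho(t,X)=m_0$ a.e.\ in $J_0$. For $\tilde\rho=\rho$ this gives
\[
\int_{\{m_0>0\}}m_0\int_{J_0}(\dv u)^-(t,X)\,dt\,d\sigma\le\iint\rho\,(\dv u)^-dx\,dt<\infty .
\]
On $J_0$ we have $h(t)=h(0)\exp\int_0^t\dv u(s,X)\,ds$. So, for $\sigma$-a.e.\ curve with $m_0>0$, the weight is bounded away from zero on $J_0$, and $J_0=[0,1]$. For every solution $\tilde\rho$ and every Borel $\phi\ge0$ it follows that
\[
\iint\phi\tilde\rho\,dx\,dt\ge\int_{\{m_0>0\}}m_0\int_0^1\phi(t,X(t))\,dt\,d\sigma .
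\]
For $\phi=1$ both sides equal $\int\rho_0\,dx$, by conservation of mass and by \eqref{rep} at $t=0$. Hence equality holds for all $\phi$. The right-hand side does not depend on $\tilde\rho$, which proves uniqueness. \qed

\subsection{Proof of Theorem \ref{uniq}(ii)}
Increasing $\kappa$, we may assume $\max\{1,q\}<\kappa<p'$. The solutions we construct are then renormalized by Theorem~\ref{main}. Choose $a\in(1-2/p,1)$ with $\kappa(1+a)<2$. This is possible because $2-2/p=2/p'$.

Let first $d=2$, with polar coordinates $(r,\theta)$. Take $\psi\in C^\infty(S^1)$ equal to $\pm1$ on two open arcs $A^\pm$, and $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Set
\[
u:=\chi(r)\,\psi(\theta)\,r^a\,e_r .
\]
Since $p(1-a)<2$, we have $u\in W^{1,p}$. If $p\ge2$, then $a>0$ and $u$ is continuous.

Put $\ell(r):=r^{1-a}/(1-a)$ and $T:=\ell(1)$, and fix $0\le\phi\in C_c^\infty(0,T)$, not identically zero. For probability densities $k^\pm\in C_c^\infty(A^\pm)$ define
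\begin{equation}\label{nozzle}
\rho:=r^{-1-a}\Big(k^-(\theta)\,\phi(t+\ell(r))+k^+(\theta)\,\phi(t-\ell(r))\Big).
\end{equation}
For $t\in[0,T]$ this function is supported in $\{r\le1\}$, and $\rho\in C([0,T];L^\kappa)$ by dominated convergence. We have
\[
r\rho\,u\cdot e_r=k^+(\theta)\phi(t-\ell(r))-k^-(\theta)\phi(t+\ell(r)).
\]
As $\ell'=r^{-a}$, the continuity equation holds for $r>0$. The integral of $|\rho u|$ over the circle of radius $r$ is bounded. The net flux through this circle is $\phi(t-\ell(r))-\phi(t+\ell(r))$, which tends to zero with $r$. Hence the equation holds across the origin. The initial datum is smooth and does not depend on $k^+$, whereas $\rho(T,\cdot)$ determines $k^+$. This gives infinitely many solutions.

If $d>2$, write $x=(x',x'')\in\R^2\times\R^{d-2}$. Use the field $\chi(|x''|)(u(x'),0)$, and multiply \eqref{nozzle} by a non-negative smooth function of $x''$ supported in the unit ball. \qed

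\begin{remark}\label{rem:mix}
Let $p=2$. Take two solutions $\rho,n$ of the form \eqref{nozzle} whose incoming profiles have disjoint supports. Let their outgoing profiles run through two bounded sequences which have disjoint supports and converge weakly to the same limit. The velocity and the initial data are fixed, and the densities are bounded in $L^\infty_tL^\kappa_x$. The mass fraction $\rho/(\rho+n)$ takes only the values $0$ and $1$, but for the weak limits it equals $1/2$ in the outgoing flow. So the compactness proved in Step 3 below can fail, for any $\kappa<2$, if neither density is square integrable.
\end{remark}

\section{Weak solutions for the two-fluid model}\label{sec:two}

In this section $d=3$, $p=2$ and $Q_T:=(0,T)\times U$. Functions on $U$ are extended by zero. The data $(\rho_0,n_0,j_0)$ have \emph{finite energy} if $\rho_0,n_0\ge0$, the momentum $j_0$ vanishes where $R_0:=\rho_0+n_0$ does, and
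\[
E_0:=\int_U\Big(\frac{|j_0|^2}{2R_0}+\frac{\rho_0^\gamma}{\gamma-1}+\frac{n_0^\alpha}{\alpha-1}\Big)dx<\infty .
\]
A \emph{finite energy weak solution} is a triple with $\rho,n\ge0$ and $u\in L^2(0,T;H^1_0(U))$ which has the following properties. The functions $\rho,n,Ru$ are weakly continuous in time and attain the data. The continuity equations hold in $(0,T)\times\R^3$, and the momentum equation holds in $Q_T$, in the sense of distributions. Finally, for a.e.\ $t$, the energy $E(t)$ of $(\rho,n,Ru)$ satisfies
\[
E(t)+\int_0^t\!\!\int_U\big(\mu|\nabla u|^2+(\mu+\lambda)|\dv u|^2\big)\,dx\,ds\le E_0 .
\]

\subsection{Auxiliary results}
Fix a smooth concave function $T_1$ with $T_1(z)=z$ on $[0,1]$ and $T_1(z)=2$ on $[3,\infty)$. Set $T_L(z):=LT_1(z/L)$. A bar denotes a weak limit in $L^1(Q_T)$ along a subsequence. We use two known results.

\begin{proposition}[\cite{VWY}, see also \cite{NP}]\label{dominated}
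Let $\gamma>9/5$ and $1<\alpha\le\gamma$. If the data have finite energy and $c^{-1}\rho_0\le n_0\le c\rho_0$ for some $c\ge1$, then \eqref{TF} has a finite energy weak solution.
\end{proposition}

The second is the identity for the effective viscous flux \cite{Lions,FNP}. It does not depend on the pressure law; see \cite[Proposition 7.36]{NoSt}.

\begin{proposition}\label{flux}
Let $(R_k,u_k,P_k)$ solve the momentum equation in \eqref{TF}, and let $R_k\ge0$ be a renormalized solution of the continuity equation with velocity $u_k$. Assume that $R_k$ is bounded in $L^\infty_tL^\alpha_x$ for some $\alpha>3/2$, that $R_k|u_k|^2$ is bounded in $L^\infty_tL^1_x$, that $P_k$ is bounded in $L^\kappa(Q_T)$ for some $\kappa>1$, and that $u_k\rightharpoonup u$ in $L^2(0,T;H^1_0)$. Then, a.e.\ in $Q_T$,
\[
\overline{P\,T_L(R)}-\overline P\ \overline{T_L(R)}=(2\mu+\lambda)\Big(\overline{T_L(R)\dv u}-\overline{T_L(R)}\,\dv u\Big).
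\]
\end{proposition}

The new ingredient is the next lemma, in which only one density is square integrable. Let $H(\rho,n):=\rho^2/(\rho+n)$, with $H(0,0):=0$.

\begin{lemma}\label{ratio}
Let $\rho\in L^2(Q_T)$ and $n\in L^{4/3}(Q_T)$ be solutions of the Cauchy problem with the same velocity $u\in L^2(0,T;H^1_0(U))$. Then
\[
\int_{Q_T}H(\rho,n)\,dx\,dt=T\int_UH(\rho_0,n_0)\,dx .
\]
\end{lemma}

\begin{proof}
Apply \eqref{integrated} to $\beta_\e(z):=z_1^2/(\e+S+\e S^2)$, where $S=z_1+z_2$. This function is allowed in Theorem~\ref{main}. We have $0\le\beta_\e\le z_1$ and $\beta_\e\to H$ as $\e\to0$. Moreover
\[
z\cdot\nabla\beta_\e-\beta_\e=\beta_\e\,\frac{\e-\e S^2}{\e+S+\e S^2}
\]
is bounded in modulus by $z_1$ and tends to zero pointwise. Since $\rho\dv u\in L^1$, the conclusion follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{twofluid}}
The assumptions imply $\gamma>9/5>\alpha$. Set
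\[
\rho_{0,k}:=\min\{\rho_0,k\}+\tfrac1k,\qquad n_{0,k}:=\min\{n_0,k\}+\tfrac1k,\qquad j_{0,k}:=\sqrt{R_{0,k}/R_0}\;j_0,
\]
with $j_{0,k}:=0$ where $R_0=0$. These data converge to the given ones in $L^1$, and their energies converge to $E_0$. Let $(\rho_k,n_k,u_k)$ be the solutions provided by Proposition~\ref{dominated}. The energy inequality bounds $\rho_k$ in $L^\infty_tL^\gamma_x$, $n_k$ and $R_k$ in $L^\infty_tL^\alpha_x$, $R_k|u_k|^2$ in $L^\infty_tL^1_x$, and $u_k$ in $L^2_tH^1_x$. By Theorem~\ref{main}, $\rho_k$, $n_k$ and $R_k$ are renormalized.

\smallskip
\emph{Step 1: pressure estimate.}
This is the usual argument \cite{FP,FNP}, and we check the exponents. Define $r>9$ by $\frac1r=\frac23-\frac1\alpha$. Let $\mathcal B$ be the Bogovskii operator, so that $\dv\mathcal B[g]=g-\fint_Ug$. For $1<\kappa<\infty$ it is bounded from $L^\kappa$ to $W^{1,\kappa}_0$, and $\|\mathcal B[\dv G]\|_\kappa\le C\|G\|_\kappa$ if $G$ has zero normal trace.

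Take $\beta(z):=T_L((1+z)^{\gamma/r})$, and put
\[
b:=\beta(\rho_k),\qquad b_1:=\rho_k\beta'(\rho_k)-\beta(\rho_k),\qquad \phi:=\mathcal B[b].
\]
All the following bounds are uniform in $k$ and $L$. The functions $b$, $b_1$ and $\nabla\phi$ are bounded in $L^\infty_tL^r_x$, and $\phi$ is bounded in $L^\infty$. By the Sobolev inequality,
\[
\de_t\phi=-\mathcal B[\dv(bu_k)]-\mathcal B[b_1\dv u_k]
\]
is bounded in $L^2_tL^{r_1}_x$, where $\frac1{r_1}=\frac16+\frac1r$. On the other hand, $R_k|u_k|^2$ is bounded in $L^1_tL^{r'}_x$, and $R_ku_k$ is bounded in $L^2_tL^{r_1'}_x\cap L^\infty_tL^1_x$.

We test the momentum equation with $\psi(t)\phi$, after the standard regularization in time. Here $\psi\in C_c^\infty((0,T);[0,1])$ and $\|\psi'\|_{L^1}\le2$. The bounds above give $\int_{Q_T}\psi P_kb\le C$. We let $\psi\to1$ and $L\to\infty$, and repeat the argument with $(n_k,\alpha)$ in place of $(\rho_k,\gamma)$. The result is
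\[
\int_{Q_T}P_k\big(\rho_k^{\gamma/r}+n_k^{\alpha/r}\big)\,dx\,dt\le C .
\]
Thus $P_k$ is bounded in $L^{1+1/r}(Q_T)$. Since $\gamma(1+\frac1r)=\gamma\,\frac{5\alpha-3}{3\alpha}\ge2$, the sequence $\rho_k$ is bounded in $L^2(Q_T)$.

\smallskip
\emph{Step 2: weak limits.}
Along a subsequence, $u_k\rightharpoonup u$ in $L^2(0,T;H^1_0)$. By the equations, $\rho_k$, $n_k$ and $R_ku_k$ converge uniformly in time in the weak topologies of $L^\gamma$, $L^\alpha$ and $L^{2\alpha/(\alpha+1)}$, respectively. Since $\alpha>3/2$, these three spaces embed compactly in $H^{-1}$. Hence all products with $u_k$ pass to the limit. The limit $(\rho,n,u)$ attains the data and solves \eqref{TF} with $\overline P$ in place of $P$. It satisfies the energy inequality by lower semi-continuity, and $\rho\in L^2(Q_T)$. It remains to prove that $\rho_k$ and $n_k$ converge in measure.

\smallskip
\emph{Step 3: compactness of the mass fraction.}
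Let $Y_k:=\rho_k/R_k$ and $Y:=\rho/R$, both set to zero where the denominator vanishes. As in \cite{VWY}, we expand
\[
\int_{Q_T}R_k|Y_k-Y|^2=\int_{Q_T}H(\rho_k,n_k)-2\int_{Q_T}\rho_kY+\int_{Q_T}R_kY^2 .
\]
By weak convergence the last two terms together tend to $-\int_{Q_T}H(\rho,n)$. Since $\alpha>4/3$, Lemma~\ref{ratio} applies both to $(\rho_k,n_k)$ and to the limit $(\rho,n)$. The function $H$ is Lipschitz and the data converge in $L^1$, so the whole expression tends to zero. By the Cauchy--Schwarz inequality,
\begin{equation}\label{frac}
\rho_k-YR_k\to0\quad\text{in }L^1(Q_T).
\end{equation}

\smallskip
\emph{Step 4: compactness of the total density.}
We adapt the argument of \cite{Fe,FNP}. Let $\nu_{t,x}$ be the Young measure of $R_k$. Its barycenter is $R$. By \eqref{frac} and the equi-integrability of $P_k$,
\[
\overline P=\int\Pi\,d\nu,\qquad \overline{P\,T_L(R)}=\int\Pi\,T_L\,d\nu,\qquad\text{where }\ \Pi(z):=(Yz)^\gamma+((1-Y)z)^\alpha .
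\]
For integers $L\ge1$ put $G_L:=\overline{P\,T_L(R)}-\overline P\ \overline{T_L(R)}$ and $e_L:=T_L(R)-\overline{T_L(R)}$. Then
\[
G_L=\int\big(\Pi(z)-\Pi(R)\big)\big(T_L(z)-T_L(R)\big)\,d\nu(z)+\big(\overline P-\Pi(R)\big)e_L .
\]
The last term is non-negative, because $\Pi$ is convex and $T_L$ is concave. Moreover $\max\{Y,1-Y\}\ge1/2$, and $T_L$ is non-decreasing and $1$-Lipschitz. With $\omega(y):=2^{-\gamma}\min\{y^{\gamma+1},y^{\alpha+1}\}$ we deduce
\begin{equation}\label{GL}
G_L\ge\int\omega\big(|T_L(z)-T_L(R)|\big)\,d\nu(z)\ge2^{-\gamma}\big(e_L^{\alpha+1}-1\big),
\end{equation}
where the second step uses Jensen's inequality.

Let $\beta_L(z):=-z\int_z^\infty T_L(y)y^{-2}\,dy$. This function is bounded and convex, it tends to zero at $0$, and $z\beta_L'-\beta_L=T_L$. Identity \eqref{integrated} holds for $\beta_L$, as one sees by using $\beta_L(\cdot+\e)-\beta_L(\e)$ and letting $\e\to0$. We write this identity for $R_k$ and for $R$, subtract, and let $k\to\infty$. With $d\pi:=(T-t)\,dx\,dt$, convexity and Proposition~\ref{flux} give
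\[
0\le\int\Big(T_L(R)\dv u-\overline{T_L(R)\dv u}\Big)d\pi=\int\Big(e_L\dv u-\frac{G_L}{2\mu+\lambda}\Big)d\pi .
\]
Therefore
\begin{equation}\label{last}
\int G_L\,d\pi\le C\|e_L\|_{L^2(\pi)} .
\end{equation}
By \eqref{GL} and \eqref{last}, the sequence $e_L$ is bounded in $L^{\alpha+1}(\pi)$. Also $0\le e_L\le R-\overline{T_L(R)}$, which tends to zero in $L^1$ as $L\to\infty$. Since $\alpha+1>2$, interpolation gives $e_L\to0$ in $L^2(\pi)$. Now \eqref{GL}, \eqref{last} and Fatou's lemma yield $\iint\omega(|z-R|)\,d\nu\,d\pi=0$. Hence $\nu=\delta_R$ a.e., that is, $R_k\to R$ in measure. By \eqref{frac}, $\rho_k\to\rho$ and $n_k\to n$ in measure. Thus $\overline P=\rho^\gamma+n^\alpha$, and the proof is complete. \qed

\appendix
\section{Estimates for maximal functions}

\subsection{Proof of Lemma \ref{asym}}
Let $\delta:=\e+|x-y|$, $B:=B_\delta(x)$ and $A^p:=\fint_B|\nabla v|^p$. Then $A^p\le M_\e|\nabla v|^p(x)$. At each Lebesgue point $z\in B$ we have the classical potential estimate
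\[
\Big|v(z)-\fint_Bv\Big|\le C\int_B\frac{|\nabla v(z')|}{|z-z'|^{d-1}}\,dz' .
\]
Following Hedberg \cite{He}, we split the integral at $|z-z'|=\theta\delta$, where $0<\theta\le1$. Summing over dyadic annuli, the inner part is at most $C\theta\delta\,g(z)$. By the inequalities of H\"older and Young, the outer part is at most
\[
C\delta A\,\Lambda(\theta)^{1/p'}\le C\delta\big(A^p+\Lambda(\theta)\big),\qquad\text{where }\ \Lambda(\theta):=\int_\theta^2r^{-\frac{d-1}{p-1}}\,dr .
\]
Choose $\theta:=(1+g(z))^{-\frac{p-1}{d-1}}$. If $p<d$, then $\theta g(z)\le W(g(z))$ and $\Lambda(\theta)\le C\theta^{-\frac{d-p}{p-1}}=CW(g(z))$. If $p\ge d$, then $\theta g(z)\le1$. Moreover $\Lambda(\theta)=\log(2+2g(z))$ for $p=d$, while $\Lambda(\theta)\le C$ for $p>d$. In all cases
\[
\Big|v(z)-\fint_Bv\Big|\le C\delta\big(A^p+W(g(z))\big).
\]
It remains to take $z=x$ and $z=y$. \qed

\subsection{Proof of Lemma \ref{olog}}
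Let $\e\le1/2$. An average of $G(t,\cdot)$ over a ball of radius $r\in[\e,1]$ is at most $2^d$ times the average over the concentric ball whose radius is the next power of $2$. There are at most $C\log(1/\e)$ such radii, and averaging at a fixed radius preserves the $L^1$ norm. Averages over balls of radius $r\ge1$ are at most $C\|G(t,\cdot)\|_{L^1}$. Hence
\[
\int_0^1\!\!\int_\Om M_\e G\,dx\,dt\le C\log(1/\e)\,\|G\|_{L^1}.
\]
For every $L>0$ we have $M_\e G\le L+M_\e(G-L)^+$, and therefore
\[
\limsup_{\e\to0}\frac1{\log(1/\e)}\int_0^1\!\!\int_\Om M_\e G\,dx\,dt\le C\|(G-L)^+\|_{L^1}.
\]
The right-hand side tends to zero as $L\to\infty$. \qed

\end{document}
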